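# Eigendecomposition in Nearly Input-Sparsity Time and a Fast Fourier Transform for Every Graph

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the problem of approximating all eigenvalues and all eigenvectors of a symmetric matrix $A\in\mathbb R^{n\times n}$. We give a randomized algorithm that finds a diagonal $\Lambda$ and a unitary $Q$ with $\|A-Q\Lambda Q^*\|\le\varepsilon\|A\|$ in the nuclear norm, the Frobenius norm, or any fixed Schatten $p$-norm with $1\le p<\infty$. It runs in time $(\mathrm{nnz}(A)+n)\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$. The matrix $Q$ is returned as a linear circuit, so $Q$ and its inverse can be applied to a vector within the same time bound. We prove the same result for the singular value decomposition. To our knowledge, the best previous bound for either problem was $\tilde O(\min\{n^\omega,\ n\cdot\mathrm{nnz}(A)\})$, even for constant $\varepsilon$.

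Combined with the nuclear sparsifiers of [Jin et al., COLT 2024], our algorithm diagonalizes the normalized adjacency matrix of any weighted graph, up to nuclear norm error $\varepsilon n$, in time $n\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$. Thus every graph has an approximate fast Fourier transform, and it can be found in sublinear time.

## 1 Introduction

Diagonalizing a symmetric matrix is expensive. The fastest general methods take about $n^\omega$ time, where $\omega$ is the matrix multiplication exponent [DDH07, BGKS22]. Spectral density estimation (SDE) avoids this cost by giving up the eigenvectors and asking for the eigenvalues only up to a small average error [CKSV18, CTU21, BKM22]. For the normalized adjacency matrix $N_G$ of an $n$-node graph, Jin, Karmarkar, Musco, Sidford, and Singh [JKMSS24] find sorted estimates with $\sum_i|\hat\lambda_i-\lambda_i(N_G)|\le\varepsilon n$ in $O(n\varepsilon^{-3})$ time.

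By Mirsky's inequality, this sum equals the minimum of the nuclear norm $\|N_G-Q\,\mathrm{diag}(\hat\lambda)\,Q^*\|_*$ over unitary $Q$. An SDE algorithm therefore asserts that a good basis $Q$ exists, but does not find it. We study the problem of finding it. We write $\|\cdot\|_{S_p}$ for the Schatten $p$-norm, so that $p=1$ is the nuclear norm and $p=2$ is the Frobenius norm.

**Problem 1.1 (Approximate Diagonalization).** Given a symmetric $A\in\mathbb R^{n\times n}$ and $\varepsilon\in(0,1)$, return a real diagonal $\Lambda$ and a unitary $Q\in\mathbb C^{n\times n}$ such that
$$\|A-Q\Lambda Q^*\|_{S_p}\le\varepsilon\|A\|_{S_p}.$$

Listing the entries of $Q$ takes $n^2$ time, but a list is not always needed. The eigenvector matrix of a cycle is the discrete Fourier transform, which is dense and can still be applied in $O(n\log n)$ time. We ask for $Q$ in a form of this kind.

**Definition 1.2 (Linear circuit).** A *linear circuit* is a sequence of instructions $y\leftarrow ax+a'x'$, where $a,a'$ are complex constants and $x,x'$ are inputs or earlier results. An algorithm *returns* a matrix $Q$ if it outputs a linear circuit for a matrix $\tilde Q$ with $\|\tilde Q-Q\|_2\le n^{-c}$. Here $c$ is any desired constant.

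The size of the circuit is at most the running time of the algorithm. Reversing the circuit gives a circuit for $\tilde Q^*$ of the same order of size.

Does every graph have an approximate eigenbasis with a circuit of nearly linear size? Can it be found without reading the whole graph? Can a general matrix be diagonalized in about the time needed to read it? We show that all three are possible.

**Theorem 1.3 (Eigendecomposition).** Fix $p\ge1$. There is a randomized algorithm that solves Problem 1.1 with probability $99/100$ in time
$$(\mathrm{nnz}(A)+n)\cdot(\varepsilon^{-1}\log n)^{O(p)}.$$
The guarantee holds simultaneously for all Schatten $q$-norms with $1\le q\le p$.

**Theorem 1.4 (Singular Value Decomposition).** Fix $p\geq 1$, and let $A\in\mathbb R^{n\times d}$ with $n\ge d$. With the same probability and running time, we can return unitaries $U,V$ and a nonnegative $n\times d$ diagonal matrix $\Sigma$ such that $\|A-U\Sigma V^*\|_{S_q}\le\varepsilon\|A\|_{S_q}$ for all $1\le q\le p$.

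Neither theorem assumes a spectral gap, a bound on the condition number, or a sparsity pattern. Neither uses fast matrix multiplication.

### 1.1 A Filtering Approach to Diagonalization

We divide the spectrum into short intervals and construct a *filter* for each, that is, a fast approximation of its spectral projector. We then turn the filters into a basis. There are three obstacles.

*The basis has no room for oversampling.* A filter of rank $k$ must supply about $k$ basis vectors, and orthonormalizing $k$ vectors explicitly is too slow. We apply the filter to a sparse random matrix with about $k$ columns. The result is essentially square and may be badly conditioned. We show that only a small fraction of its singular values are small, so a low-degree polynomial orthonormalizes most of it.

*The result is not unitary.* It is only a contraction, and the defective directions at small eigenvalues can far outnumber all the large eigenvalues. A repair that is accurate on average could destroy the top eigenvectors. We use the Russo–Dye theorem [RD66] as a rounding algorithm. It replaces a contraction $X$ by a random unitary whose *expectation is $X$*, and we show that this unitary has a small circuit. Because the rounding is unbiased, it is accurate for every group of columns at once.

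*Filters for small eigenvalues are expensive.* A polynomial filter at scale $x$ needs degree about $\|A\|_2/x$. We instead reweight a few rows and columns of $A$, separately for each scale, so that linear systems in the reweighted matrix can be solved in nearly linear time. The change has low rank, so it moves the filter only slightly in the Frobenius norm.

### 1.2 Comparison to Prior Work

**Diagonalization.** Spectral divide and conquer takes nearly $n^\omega$ time and reaches high accuracy [DDH07, BGKS22]. In exact arithmetic, Lanczos tridiagonalization takes $O(n\cdot\mathrm{nnz}(A))$ time. Eigenvector matrices with small circuits are known for tridiagonal and related rank-structured matrices [GE95, VXCB16]. We know of no earlier subquadratic algorithm for Problem 1.1, even for bounded-degree graphs and $\varepsilon=1/10$.

**Eigenvalues without eigenvectors.** Musco et al. [MNSUW18] approximate spectral histograms in $o(n^\omega)$ time. Dereziński and Sidford [DS26] approximate the nuclear norm in time $\tilde O((\mathrm{nnz}(A)+d^2)\,\mathrm{poly}(1/\varepsilon))$. Bhattacharjee et al. [BJMMR25] sharpen SDE by deflation, and [PWYY26, LLY26] prove query lower bounds for SDE on graphs. Principal component projection [FMMS16] applies a single spectral projector to a vector. None of these methods produces a full basis.

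**Graph Fourier transforms.** Several works fit a product of sparse factors to an eigenbasis [KTG14, LGT18, FB19]. Closest to our construction are the filter banks of Li, Jin, and Shuman [LJS19], which combine polynomial filters with random sampling. As far as we know, none of them guarantees a unitary transform of nearly linear size and small error for every graph.

**Techniques.** Applying a spectral projector to a random subspace is the basic step of [DDH07]. Rational filters and randomly shifted intervals appear in [FMMS16, MNSUW18]. Our rounding formula is the Möbius transformation in Harris's proof of the Russo–Dye theorem [Har72]. We combine the filters as one combines successive quantum measurements. Our solver follows the recursive preconditioning of [ST14] and the alternation between rows and columns in [DS26]. Our reweighting is modeled on [CLMMPS15, CP15].

### 1.3 Applications to Sublinear Time Graph Algorithms

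We use the adjacency query model of [JKMSS24]. One query returns the weighted degree of a chosen vertex and its $i$-th heaviest edge.

**Theorem 1.5 (Fast Graph Fourier Transform).** There is a randomized algorithm that, for any weighted graph $G$, makes $O(n\varepsilon^{-2})$ queries and runs in time $n\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$. With probability $99/100$ it returns a real diagonal $\Lambda$ and a unitary $Q$ such that
$$\|N_G-Q\Lambda Q^*\|_F\le\varepsilon\sqrt n,\qquad\text{and hence}\qquad\|N_G-Q\Lambda Q^*\|_*\le\varepsilon n.$$

In particular, the columns $q_i$ of $Q$ satisfy $\frac1n\sum_i\|N_Gq_i-\Lambda_{ii}q_i\|^2\le\varepsilon^2$. The query bound is the one that [JKMSS24] obtain for the eigenvalues alone. The decompositions also support the usual uses of an eigenbasis.

**Corollary 1.6.**

(a) For two $n$-node graphs $G,H$, in time $n\cdot\mathrm{poly}(\varepsilon^{-1}\log n)$ and with probability $98/100$, we can return a unitary $R$ for which $\|N_G-RN_HR^*\|_*$ is within $4\varepsilon n$ of its minimum over all unitaries.

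(b) If $\Lambda,Q$ solve Problem 1.1 for $p=2$, then every $1$-Lipschitz function $f$ satisfies $\|f(A)-Qf(\Lambda)Q^*\|_F\le\varepsilon\|A\|_F$.

(c) For every $k$, keeping the $k$ largest entries of $\Sigma$ in Theorem 1.4 gives a rank-$k$ approximation whose Schatten $p$-norm error is within $2\varepsilon\|A\|_{S_p}$ of optimal. The running time does not depend on $k$.

### 1.4 Limitations and Open Problems

Our bounds do not cover the spectral norm, $p=\infty$. That case would require counting exactly the eigenvalues on each side of a spectral gap, and we leave it open.

The exponent of $1/\varepsilon$ is large and we have not optimized it. For graph eigenvalues alone, [JKMSS24] is much faster. A polylogarithmic dependence on $1/\varepsilon$ would give nearly quadratic time triangle detection, by the reductions in [MNSUW18].

Our algorithms are randomized and are analyzed in exact arithmetic. Like the Fourier matrix, our $Q$ is complex even though $A$ is real.

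### 1.5 Paper Organization and Preliminaries

**Paper Organization.** Section 2 turns filters into unitary bases. Section 3 gives the linear system solver, and Section 4 uses it to construct filters. Section 5 proves the results stated above.

**Notation.** We write $\|M\|_2$ for the spectral norm and $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$ for the singular values. A *contraction* has $\|M\|_2\le1$. A *partial isometry* has all nonzero singular values equal to $1$. For symmetric $B$ we set $|B|=(B^2)^{1/2}$. We write $M\approx_\xi M'$ if $(1-\xi)M'\preceq M\preceq(1+\xi)M'$. The *dilation* of $M$ is $\begin{pmatrix}0&M\\M^\top&0\end{pmatrix}$.

We work in the Real RAM model. The notation $\tilde O$ hides powers of $\log n$. "With high probability" (whp) means with failure probability $n^{-c}$ for any desired constant $c$. We assume that $A\ne0$, that $n$ exceeds a large constant, and that $1/n\le\varepsilon\le1/10$. For smaller $n$ or $\varepsilon$, a dense method meets our time bounds.

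**Fast Matrices.** Let $\tau=\mathrm{nnz}(A)+n$, and let $\delta\in(0,1/4)$ be a parameter with $1/\delta\le n^{O(1)}$. A quantity is *moderate* if it is at most $(\delta^{-1}\log n)^{O(1)}$. A matrix $M$ is *fast* if, for every $\xi\in(0,1/2)$, we can construct in time $\tau\cdot(\delta^{-1}\log(n/\xi))^{O(1)}$ a circuit for a matrix within $\xi$ of $M$ in spectral norm.

**Fact 1.7.** For fast matrices of norm $n^{O(1)}$, the following are fast:

(i) adjoints, submatrices, and sums, products or block arrangements of moderately many of them;

(ii) polynomials of moderate degree $\Delta$ with coefficients at most $4^\Delta$ in magnitude;

(iii) $(I-X)^\alpha$ for $|\alpha|\le1$, if $\|X\|_2\le1-\gamma$ for a known $\gamma$ with $1/\gamma$ moderate.

*Proof.* For (i) and (ii), approximate the arguments to accuracy $\xi n^{-t}$ for a sufficiently large moderate $t$. For (iii), the binomial series has coefficients of magnitude at most $1$. Truncate it after $O(\gamma^{-1}\log(1/\gamma\xi))$ terms, and approximate $X$ to accuracy $\xi\gamma^2/8$. ∎

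We nest these operations only a constant number of times.

**Preliminary Facts.** We use the following standard results.

**Fact 1.8** ([Bha97]). If $H,H'$ are Hermitian and $f$ is $L$-Lipschitz on an interval containing their spectra, then $\|f(H)-f(H')\|_F\le L\|H-H'\|_F$.

**Fact 1.9** (Matrix Bernstein [Tro12]). Let $Z_i$ be independent real mean-zero matrices with $O(n)$ rows and columns. Suppose $\|Z_i\|_2\le R$, and that $\sum_i\mathbb EZ_iZ_i^\top$ and $\sum_i\mathbb EZ_i^\top Z_i$ have norm at most $v$. Then whp $\|\sum_iZ_i\|_2=O(\sqrt{v\log n}+R\log n)$.

**Fact 1.10** (Gaussian sketching). From the products of a real matrix $M$ with $O(\nu^{-2}\log n)$ Gaussian vectors, we can whp estimate $\|M\|_F$ and all row norms of $M$ within a factor $1\pm\nu$.

**Fact 1.11** (Preconditioned Chebyshev iteration; see [ST14]). Let $M,Z$ be positive definite with $aM^{-1}\preceq Z\preceq a'M^{-1}$ for known $a,a'>0$. There is a symmetric $Z'\approx_\xi M^{-1}$ that can be applied with $O(\sqrt{a'/a}\,\log(1/\xi))$ vector operations and multiplications by $M$ and $Z$.

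## 2 From Filters to Unitary Bases

In this section we show that approximate filters determine a fast approximate SVD. The accuracy of the $j$-th filter is measured against a budget $K_j$. The budgets may differ by polynomial factors, and the algorithm does not need to know them.

**Theorem 2.1.** Let $n\ge d$ and let $J$ be moderate. Let $W_1,\dots,W_J\in\mathbb R^{n\times d}$ be partial isometries with mutually orthogonal row spaces and mutually orthogonal column spaces. Let $1\le K_1\le\dots\le K_J$ satisfy $k_j:=\mathrm{rank}\,W_j\le K_j$. Suppose we are given fast real contractions $G_j$ with
$$\|G_j-W_j\|_F^2\le\delta K_j .$$
With probability $0.996$, we can construct fast unitaries $U\in\mathbb C^{n\times n}$ and $V\in\mathbb C^{d\times d}$, and $n\times d$ diagonal $0/1$ matrices $D_1,\dots,D_J$ with disjoint supports, such that for all $j$,
$$\mathrm{rank}\,D_j=O(K_j)\qquad\text{and}\qquad\|UD_jV^*-W_j\|_F^2=O(J^2\delta^{1/5}K_j).$$

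The proof uses two lemmas.

### 2.1 Unbiased Rounding to a Unitary Matrix

**Lemma 2.2.** Let $X$ be a square matrix with $\|X\|_2\le\rho<1$. Set $E=(I-X^*X)^{1/2}$ and $E'=(I-XX^*)^{1/2}$. For $|z|=1$, define
$$\Theta_X(z)=X+zE'(I+zX^*)^{-1}E .$$
Then $\Theta_X(z)$ is unitary, and $\mathbb E\,\Theta_X(z)=X$ when $z$ is uniform on the unit circle. If $X$ is fast and $1/(1-\rho)$ is moderate, then $\Theta_X(z)$ is fast.

*Proof.* The singular value decomposition of $X$ shows that $XE=E'X$. Hence the block matrix $\begin{pmatrix}X&E'\\E&-X^*\end{pmatrix}$ is unitary.

Given a vector $x$, let $y=z(I+zX^*)^{-1}Ex$, so that $Ex-X^*y=\bar zy$. The block matrix maps $(x,y)$ to $(\Theta_X(z)x,\ \bar zy)$. Comparing norms gives $\|\Theta_X(z)x\|=\|x\|$, so $\Theta_X(z)$ is unitary.

The Neumann series expresses $\Theta_X(z)$ as a uniformly convergent power series in $z$ with constant term $X$. This gives the expectation. The last claim follows from Fact 1.7. ∎

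### 2.2 Sparse Sketches Without Oversampling

For $r\ge1$ and $\gamma\in(0,1)$, let $q=\min\{1,1/(\gamma r)\}$. An *$(r,\gamma)$-sketch* is an $n\times r$ matrix $S$ with independent entries $\beta g/\sqrt{qr}$, where $\beta\sim\mathrm{Ber}(q)$ and $g$ is an independent standard Gaussian. It satisfies $\mathbb ESS^\top=I$. Whp it has $O(n/\gamma)$ nonzero entries and is sampled in $\tilde O(n/\gamma)$ time.

The next lemma says that the sketch captures all but a small part of a $k$-dimensional subspace, even when $r=k$.

**Lemma 2.3.** Let $O\in\mathbb R^{n\times k}$ have orthonormal columns, and let $S$ be an $(r,\gamma)$-sketch. Then $\Psi=\gamma\,\mathrm{tr}(O^\top SS^\top O+\gamma I)^{-1}$ satisfies
$$\mathbb E\Psi\le(k-r)_++5\gamma^{1/3}r .$$

*Proof.* Let $y_1,\dots,y_r$ be the columns of $O^\top S$, and define
$$R_l=\Big(\gamma I+\sum_{i\ne l}y_iy_i^\top\Big)^{-1},\qquad a_l=y_l^\top R_ly_l,\qquad t_l=\frac{\mathrm{tr}R_l}{r}.$$
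The Sherman–Morrison formula gives $k-\Psi=\sum_la_l/(1+a_l)$. Equivalently,
$$\Psi=k-r+\sum_{l=1}^r\frac1{1+a_l}.\tag{1}$$

Fix $l$ and condition on the other columns. Then $a_l=s^\top Ts$, where $s$ is the $l$-th column of $S$ and $T=OR_lO^\top$. We have $0\preceq T\preceq\gamma^{-1}I$ and $\mathrm{tr}\,T=rt_l$.

Given the Bernoulli variables $\beta_i$ of $s$, the mean of $a_l$ is $\mu=\frac1{qr}\sum_i\beta_iT_{ii}$. Over the choice of the $\beta_i$, we have $\mathbb E\mu=t_l$ and
$$\mathrm{Var}\,\mu=\frac{1-q}{qr^2}\sum_iT_{ii}^2\le\frac{(1-q)\,t_l}{\gamma qr}\le t_l .$$
So $\mathbb P[\mu<t_l/2]\le4/t_l$ by Chebyshev's inequality.

Given the $\beta_i$, the variable $a_l$ is a nonnegative combination of squares of independent standard Gaussians, with coefficients summing to $\mu$. Thus $\mathbb Ee^{-xa_l}\le(1+2x\mu)^{-1/2}$ for $x\ge0$, and
$$\mathbb E\frac1{1+a_l}=\int_0^\infty e^{-x}\,\mathbb Ee^{-xa_l}\,dx\le\sqrt{\frac{\pi}{2\mu}} .$$
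Averaging over the $\beta_i$ gives
$$\mathbb E\Big[\frac1{1+a_l}\ \Big|\ \text{other columns}\Big]\le\min\Big\{1,\ \frac4{t_l}+\sqrt{\frac\pi{t_l}}\Big\}\le\frac4{\sqrt{t_l}} .\tag{2}$$

Removing a column can only increase the inverse, so $t_l\ge\Psi/(\gamma r)$. If $\Psi>\gamma^{1/3}r$, it follows that $t_l>\gamma^{-2/3}$ for every $l$. By (1), we therefore always have
$$\Psi\le\gamma^{1/3}r+(k-r)_++\sum_l\frac{\mathbf 1[t_l>\gamma^{-2/3}]}{1+a_l}.$$
By (2), each term of the sum has expectation at most $4\gamma^{1/3}$. ∎

### 2.3 Proof of Theorem 2.1

Set $\gamma=\delta^{3/5}$, $\rho=1-\sqrt\delta$, and $P_j=W_j^\top W_j$.

**Step 1: Estimate the ranks.** By Fact 1.10, we compute whp numbers $a_j$ with
$$\big|a_j-\|G_j\|_F\big|\le\sqrt\delta\,\max\{1,\|G_j\|_F\}.$$
Condition on this event, and let $r_j$ be the integer nearest to $a_j^2$.

Since $\big|\|G_j\|_F-\sqrt{k_j}\big|\le\sqrt{\delta K_j}$, we have $|a_j-\sqrt{k_j}|\le3\sqrt{\delta K_j}$, and so $|a_j^2-k_j|\le15\sqrt\delta K_j$. Because $k_j$ is an integer, rounding at most doubles this error:
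$$|r_j-k_j|\le30\sqrt\delta K_j .\tag{3}$$
In particular $r_j=O(K_j)$. We also have $r_j=O(d)$, and $\|G_j\|_F^2\le6r_j$ whenever $r_j\ge1$.

**Step 2: Find an approximate basis for each block.** If $r_j=0$, let $Y_j$ have no columns. Otherwise draw an $(r_j,\gamma)$-sketch $S_j$ and set
$$N_j=G_j^\top S_j,\qquad Y_j=N_j(N_j^\top N_j+\gamma I)^{-1/2}.$$
The matrix $Y_j$ is always a contraction.

We check that it is fast. Write $N_j=\sum_{i,l}(S_j)_{il}\,G_j^\top e_ie_l^\top$. The two variance matrices of this sum are $G_j^\top G_j\preceq I$ and $(\|G_j\|_F^2/r_j)I\preceq6I$. Whp all entries of $S_j$ are $O(\sqrt{\log n})$, and truncating them at that level keeps their mean zero. So $\|N_j\|_2=O(\log^{3/2}n)$ whp by Fact 1.9, and $Y_j$ is then fast by Fact 1.7. This event affects only the running time, and we do not condition on it below.

Next we compare $Y_j$ with its ideal version. Let $\phi(t)=t/(t+\gamma)$, so that $Y_jY_j^\top=\phi(N_jN_j^\top)$, and let $\bar N_j=W_j^\top S_j$. The function $x\mapsto\phi(x^2)$ is $\gamma^{-1/2}$-Lipschitz. Applying Fact 1.8 to the dilations of $N_j$ and $\bar N_j$ gives
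$$\|Y_jY_j^\top-\phi(\bar N_j\bar N_j^\top)\|_F\le\sqrt{2/\gamma}\,\|N_j-\bar N_j\|_F .$$
Moreover $\mathbb E\|N_j-\bar N_j\|_F^2=\|G_j-W_j\|_F^2\le\delta K_j$.

We have $\mathrm{tr}\big(P_j\phi(\bar N_j\bar N_j^\top)\big)=k_j-\Psi$, where $\Psi$ is the quantity of Lemma 2.3 for the column space of $W_j$. Since $\|P_j\|_F=\sqrt{k_j}$, we conclude that
$$\mathbb E\,\mathrm{tr}(Y_j^\top P_jY_j)\ \ge\ k_j-(k_j-r_j)_+-5\gamma^{1/3}r_j-\sqrt{2k_j\delta K_j/\gamma}\ =\ k_j-O(\delta^{1/5}K_j).$$
By (3), the final bound also holds when $r_j=0$.

Now list the columns of $Y_1,\dots,Y_J$ in order, and discard all but the first $d$. Since $\sum_ik_i\le d$, block $j$ loses at most $\sum_{i\le j}|r_i-k_i|=O(J\sqrt\delta K_j)$ columns. Each lost column lowers the trace above by at most $1$. From now on $Y_j$ denotes the remaining block and $r_j'\le r_j$ its number of columns. Then
$$\mathbb E\,\mathrm{tr}(Y_j^\top P_jY_j)\ge k_j-O(J\delta^{1/5}K_j).\tag{4}$$

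**Step 3: Combine the blocks into two contractions.** Define
$$L_j=(I-G_1G_1^\top)\cdots(I-G_{j-1}G_{j-1}^\top)\,G_j,\qquad R_j=(I-G_1^\top G_1)\cdots(I-G_{j-1}^\top G_{j-1})\,G_j^\top,$$
and
$$X_L=[\,L_1Y_1,\ \dots,\ L_JY_J\,],\qquad X_R=[\,R_1G_1Y_1,\ \dots,\ R_JG_JY_J\,].$$
Pad $X_L$ and $X_R$ with zero columns to make them square. Both are fast by Fact 1.7.

We claim that both are contractions. Put $H_j=G_jG_j^\top$ and $\Gamma_{J+1}=0$, and let $\Gamma_j=H_j+(I-H_j)\Gamma_{j+1}(I-H_j)$. Since $t+(1-t)^2\le1$ on $[0,1]$, backward induction gives $\Gamma_j\preceq I$. Hence
$$X_LX_L^\top\preceq\sum_jL_jL_j^\top=\Gamma_1\preceq I .$$
The argument for $X_R$ is the same.

If every $G_i$ is replaced by $W_i$, then $L_j$ becomes $W_j$ and $R_jG_j$ becomes $P_j$, by orthogonality. All factors are contractions, and only indices $i\le j$ occur, for which $K_i\le K_j$. Replacing one factor at a time gives
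$$\|L_j^\top W_jR_jG_j-P_j\|_F\le4J\sqrt{\delta K_j}.$$
Together with (4) and $\|Y_jY_j^\top\|_F\le\sqrt{r_j}$, this yields
$$\mathbb E\,\mathrm{tr}\big((L_jY_j)^\top W_j(R_jG_jY_j)\big)\ge k_j-O(J\delta^{1/5}K_j).\tag{5}$$

**Step 4: Round.** Draw independent uniform $z,z'$ on the unit circle, and set
$$U=\Theta_{\rho X_L}(z),\qquad V=\Theta_{\rho X_R}(z').$$
These are fast unitaries by Lemma 2.2. Let $D_j$ have ones in the diagonal positions that index the columns of block $j$, and let $U_j,V_j$ be the corresponding columns of $U,V$. Then
$$\|UD_jV^*-W_j\|_F^2=r_j'+k_j-2\,\mathrm{Re}\,\mathrm{tr}(U_j^*W_jV_j).$$
Given the sketches, $U_j$ and $V_j$ are independent, with means $\rho L_jY_j$ and $\rho R_jG_jY_j$. So (3) and (5) give
$$\mathbb E\|UD_jV^*-W_j\|_F^2=O(J\delta^{1/5}K_j).$$
Markov's inequality and a union bound over $j$ complete the proof. ∎

## 3 Linear Systems in Flat Matrices

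In this section we identify a class of matrices for which regularized linear systems can be solved in nearly linear time, although the condition number may be polynomially large.

**Definition 3.1.** A symmetric $B\in\mathbb R^{n\times n}$ is *$\theta$-flat* if every diagonal entry of $|B|$ is at most $\theta$.

A $\theta$-flat matrix satisfies $\|B\|_2\le\mathrm{tr}|B|\le n\theta$.

**Theorem 3.2.** Let $B$ be $\theta$-flat, let $m=\mathrm{nnz}(B)+n$, and let $\eta>0$. After $\tilde O(m)$ time of preprocessing, which succeeds whp, we can construct for any $\xi\in(0,1/2)$ a circuit for a matrix within $\xi$ of $\eta^2(B^2+\eta^2I)^{-1}$ in spectral norm. The construction takes time $\tilde O\big(m(1+\theta/\eta)\log(1/\xi)\big)$.

The idea is that raising the regularization by a factor $L$ costs $\tilde O(L)$ iterations. It also allows us to sample both rows and columns at rate $1/L$, which divides the number of nonzero entries by $L^2$.

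Let $X=|B|^{1/2}$. Call a diagonal matrix $S$ *$\mu$-faithful* if
$$\pm X(S^2-I)X\preceq\tfrac14(|B|+\mu I).$$
Such a matrix is also $\mu'$-faithful for every $\mu'\geq\mu$.

A *sample at rate $q$* is a diagonal matrix whose entries are independently $q^{-1/2}$ with probability $q$ and $0$ otherwise. The vectors $z_i=(|B|+\mu I)^{-1/2}Xe_i$ satisfy $\|z_i\|^2\le\theta/\mu$ and $\sum_iz_iz_i^\top\preceq I$. So by Fact 1.9, a sample at rate $q\ge C_0\theta\log n/\mu$ is $\mu$-faithful whp, for a large constant $C_0$.

**Lemma 3.3.** If $S$ and $S'$ are $\mu$-faithful, then $S'BS^2BS'+\mu^2I\approx_{1/2}S'B^2S'+\mu^2I$.

*Proof.* Write $B=X\,\mathrm{sgn}(B)\,X$. Faithfulness of $S$ gives
$$\pm(BS^2B-B^2)\preceq\tfrac14(B^2+\mu|B|).$$
Let $\Pi$ project onto the eigenvectors of $|B|$ with eigenvalue at most $\mu$. Then $\mu|B|\preceq B^2+\mu X\Pi X$. Faithfulness of $S'$ gives
$$\|S'X\Pi XS'\|_2=\|\Pi XS'^2X\Pi\|_2\le\tfrac32\mu .$$
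Combining these bounds, $\pm S'(BS^2B-B^2)S'\preceq\frac12S'B^2S'+\frac38\mu^2I$. ∎

*Proof of Theorem 3.2.* We may assume $\eta\le\theta$, since otherwise $B$ is $\eta$-flat.

**The chain.** Let $L=C_1\log n$ for a large constant $C_1$, and let $\mu_j=L^jC_0\theta\log n$. Put $S_0=S_1=I$. For $j\ge1$, let $S_{j+1}$ be an independent sample at rate $L^{-j}$. Whp each $S_{j+1}$ is $\mu_j$-faithful.

Define $B_j=S_jBS_{j+1}$ and $m_j=2^{j+2}L^{1-2j}m$. Let $\ell=O(\log n)$ be the first index with $m_\ell<1$. Since $\mathbb E\,\mathrm{nnz}(B_j)\le L^{1-2j}m$, with probability at least $1/2$ we have $\mathrm{nnz}(B_j)\le m_j$ for all $j\le\ell$. We resample until this holds, which whp takes $O(\log n)$ attempts. Then $B_\ell=0$. Also $\|B_j\|_2\le L^j\|B\|_2\le n\mu_j$.

Set
$$M_j=B_j^\top B_j+\mu_j^2I,\qquad H_j=B_{j+1}B_{j+1}^\top+\mu_{j+1}^2I .$$
We have $B_j^\top B_j=S_{j+1}BS_j^2BS_{j+1}$ and $B_{j+1}B_{j+1}^\top=S_{j+1}BS_{j+2}^2BS_{j+1}$. All three samples are $\mu_{j+1}$-faithful. Two applications of Lemma 3.3 give
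$$H_j/(3L^2)\preceq M_j\preceq3H_j .\tag{6}$$

**The recursion.** Let $\xi_0=1/(4n^2)$. We construct symmetric matrices $Z_j\approx_{\xi_0}M_j^{-1}$, starting from $Z_\ell=\mu_\ell^{-2}I$. The Woodbury identity states that
$$H_j^{-1}=\mu_{j+1}^{-2}\big(I-B_{j+1}M_{j+1}^{-1}B_{j+1}^\top\big).$$
Since $B_{j+1}M_{j+1}^{-1}B_{j+1}^\top\preceq I$, substituting $Z_{j+1}$ for $M_{j+1}^{-1}$ changes the right side by at most $\xi_0\mu_{j+1}^{-2}$ in norm. Since $H_j\preceq(1+n^2)\mu_{j+1}^2I$, the resulting matrix is $\approx_{1/2}H_j^{-1}$. By (6) and Fact 1.11, we obtain $Z_j$ from it with $\Delta=O(L\log n)$ iterations.

**The cost.** For $j\geq1$, we run level $j$ only on the coordinates that index a nonzero column of $B_j$ or a nonzero row of $B_{j+1}$. There are $O(m_j)$ of them, and $M_j$ and $H_j$ are block diagonal with respect to this set. Level $j-1$ uses $Z_j$ only in the product $B_jZ_jB_j^\top$, so the other coordinates are never needed.

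The cost $T_j$ of applying $Z_j$ thus satisfies $T_j\le\Delta\,(T_{j+1}+O(m_j))$. For $C_1$ large enough, $2\Delta/L^2\le1/2$. Hence
$$T_0=O\Big(\sum_j\Delta^{j+1}m_j\Big)=O(\Delta Lm)=\tilde O(m).$$

Finally, $M_0=B^2+\mu_0^2I$ lies between $B^2+\eta^2I$ and $(\mu_0/\eta)^2(B^2+\eta^2I)$. One more application of Fact 1.11, with preconditioner $Z_0$, proves the theorem. ∎

## 4 Spectral Filters at Every Scale

In this section $A\in\mathbb R^{n\times n}$ is symmetric, with singular values $\sigma_i$. The power method finds whp a number $b$ with $\|A\|_2\le b\le2\|A\|_2$ in time $\tilde O(\tau)$.

### 4.1 Flattening a Matrix

We first show that a matrix can be made flat by shrinking a few of its rows and columns.

**Lemma 4.1.** Let $\theta\ge b/n^{O(1)}$. In time $\tilde O(\tau)$ we can whp compute a $5\theta$-flat matrix $B$ with $\mathrm{nnz}(B)\le\mathrm{nnz}(A)$ that agrees with $A$ outside the rows and columns in a set $T$, where
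$$|T|\le\sum_{i:\,\sigma_i\ge\theta}\frac{\sigma_i}{\theta}.$$

*Proof.* If $\theta\ge b$, take $B=A$. Otherwise set
$$\Gamma=\max\{1,\,2\log(b/\theta)\},\qquad\beta=\frac1{10\Gamma},\qquad\nu=\frac\beta{30}.$$
For $u\in\mathbb R^n$ and $t\in[\theta,b]$, let $\Omega=\mathrm{diag}(e^{u_i})$ and $B_u=\Omega^{1/2}A\Omega^{1/2}$. Define
$$x_i(u,t)=\big[(I+B_u^2/t^2)^{1/2}\big]_{ii},\qquad\Phi_t(u)_i=(1-\beta)\min\big\{0,\ u_i-\log(x_i(u,t)/4)\big\}.$$

**The map $\Phi_t$ contracts.** The matrix geometric mean
$$M\#M'=M^{1/2}(M^{-1/2}M'M^{-1/2})^{1/2}M^{1/2}$$
is monotone in each positive definite argument and jointly homogeneous of degree one [Bha07, Chapter 4]. Direct substitution gives
$$e^{-u_i}x_i(u,t)=\big[\Omega^{-1}\#(\Omega^{-1}+A\Omega A/t^2)\big]_{ii}.$$
Changing $u$ by at most $s$ in each coordinate changes both arguments by a factor of at most $e^s$ in the Loewner order. Also, $\log x_i(u,t)$ is $1$-Lipschitz in $\log t$. Therefore
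$$\|\Phi_t(u)-\Phi_{t'}(u')\|_\infty\le(1-\beta)\|u-u'\|_\infty+|\log(t/t')| .\tag{7}$$

**The iteration.** Choose $b=t_0>t_1>\dots>t_H=\theta$ with $\log(t_s/t_{s+1})\le\nu$ and $H=O(\Gamma^2)$. Let $u^0=0$. Obtain $u^{s+1}$ by evaluating $\Phi_{t_s}(u^s)$ with each $x_i$ replaced by an estimate $\tilde x_i\in[e^{-\nu}x_i,e^\nu x_i]$. We claim that for every $s$,
$$u^s\in[-\Gamma,0]^n\qquad\text{and}\qquad\|\Phi_{t_s}(u^s)-u^s\|_\infty\le\tfrac1{10}.\tag{8}$$
At $s=0$ we have $x_i\le\sqrt2$, so $\Phi_{t_0}(0)=0$.

Assume (8) for $s$. Then $\|u^{s+1}-u^s\|_\infty\le\frac1{10}+\nu$. By (7), the next residual is at most $(1-\beta)(\frac1{10}+\nu)+2\nu\le\frac1{10}$.

For the range, write $u=u^s$. Jensen's inequality gives
$$x_i^2\le1+(B_u^2)_{ii}/t_s^2\le1+e^{u_i}b^2/\theta^2\le2e^{u_i+\Gamma}.$$
Hence $u_i-\log(\tilde x_i/4)\ge(u_i-\Gamma)/2\ge-\Gamma$. This proves (8) for $s+1$.

**Every iterate is flat.** By (8), $u_i-\frac1{10}\le(1-\beta)(u_i-\log(x_i/4))$. So
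$$(1-\beta)\log(x_i/4)\le\tfrac1{10}+\beta\Gamma=\tfrac15,$$
which gives $x_i\le4e^{2/9}<5$. Since $|B_u|\preceq t(I+B_u^2/t^2)^{1/2}$, the matrix $B_{u^s}$ is $5t_s$-flat.

**Computing the estimates.** Write $B=B_{u^s}$ and $t=t_s$. Let $h=\lceil\log_2(50n^2)\rceil$ and $R_l=2^lt^2(B^2+2^lt^2I)^{-1}$. Then
$$I+\frac{B^2}{t^2}=2^h\Big(I+\frac{B^2}{2^ht^2}\Big)\prod_{l=1}^h\Big(I-\frac{R_l}2\Big).$$
The factors in parentheses commute, and each is within $1/2$ of the identity. By Theorem 3.2 and Fact 1.7 with constant $\delta$, we can apply $(I+B^2/t^2)^{1/4}$ to accuracy $1/n$ in time $\tilde O(\tau)$. Its squared row norms are the numbers $x_i\ge1$. So Fact 1.10 gives the estimates $\tilde x_i$ in time $\tilde O(\tau)$.

**Few rows change.** We output $B_{u^H}$ and $T=\{i:u_i^H<0\}$. Let $s=H-1$. For $i\in T$,
$$u_i^s-\log(\tilde x_i/4)=\frac{u_i^H}{1-\beta}\le u_i^H\le u_i^s+\tfrac1{10}+\nu,$$
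so $x_i(u^s,t_s)\ge4e^{-1/10-2\nu}\ge3$.

The sum of any $|T|$ diagonal entries of a symmetric matrix is at most the sum of its $|T|$ largest eigenvalues. Since $\sigma_l(B_{u^s})\le\sigma_l$ and $t_s\ge\theta$, we get
$$3|T|\le\sum_{l\le|T|}\Big(1+\frac{\sigma_l}\theta\Big)\le2|T|+\sum_{l:\,\sigma_l\ge\theta}\frac{\sigma_l}\theta .\qquad∎$$

### 4.2 Constructing the Filters

The error budget at scale $x>0$ is
$$K(x)=\sum_{i:\,\sigma_i\ge x/4}\frac{4\sigma_i}{x}.$$
This function is nonincreasing, and it is at least the number of singular values that are at least $x/4$. Each of its terms is at least $1$, so
$$K(x)\le(4\|A\|_{S_q}/x)^q\qquad\text{for all }q\ge1.\tag{9}$$

**Theorem 4.2.** Let $\delta\le\varepsilon$. With probability $0.996$, we can find $J=O(\varepsilon^{-1}\log n)$ disjoint intervals and fast real matrices $0\preceq F_j\preceq I$ with the following properties. The family of intervals is symmetric about $0$, and their centers satisfy $|c_1|\ge\dots\ge|c_J|$. Let $P_j$ be the spectral projector of $A$ for the $j$-th interval, and let $K_j=K(|c_j|)$. Then:

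(a) $1\le K_1\le\dots\le K_J$ and $\mathrm{rank}\,P_j\le K_j$.

(b) $\|F_j-P_j\|_F^2\le\delta K_j$.

(c) Each eigenvalue $\lambda$ in the $j$-th interval has $|\lambda-c_j|\le\varepsilon|\lambda|$. Each eigenvalue outside the intervals has $|\lambda|\le\varepsilon\|A\|_2/n$.

*Proof.* **The intervals.** Let $h=\lceil\varepsilon^{-1}\log(4n/\varepsilon)\rceil$. Draw $\zeta$ uniformly from $[0,1)$ and set $b_l=be^{\varepsilon(1+\zeta-l)}$. The intervals are $\pm(b_{l+1},b_l]$ for $1\le l\le h$.

We have $\|A\|_2\le b_1\le4\|A\|_2$ and $b_{h+1}\le\varepsilon\|A\|_2/n$. An interval with center $c$ has half-width $w=|c|\tanh(\varepsilon/2)$, which lies between $\varepsilon|c|/3$ and $\varepsilon b_{l+1}$. These observations give (a) and (c).

**Few eigenvalues lie near an endpoint.** Let $\gamma=\delta/(10^4h)$. Call an eigenvalue $\lambda$ *critical* if $|\log(|\lambda|/b_l)|\le2\gamma\varepsilon$ for some $l$. This has probability at most $4\gamma$.

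Let $x_l=be^{-\varepsilon l}$, which does not depend on $\zeta$. By Markov's inequality, with probability $1-1/300$ the following holds for all $l\le h$: at most a $\delta/8$ fraction of the eigenvalues with $|\lambda|\ge x_l/2$ are critical.

Fix one of the intervals $\pm(b_{l+1},b_l]$, with center $c$, half-width $w$, projector $P$, and budget $K=K(|c|)$. An eigenvalue within $\gamma w$ of an endpoint is critical and has $|\lambda|\ge x_l/2$. Since $x_l/2\ge|c|/4$, there are at most $\delta K/8$ such eigenvalues.

**An ideal filter.** Let
$$R(\lambda)=\frac{w^2}{(\lambda-c)^2+w^2},\qquad g(t)=\mathbb P[\mathrm{Bin}(\Delta,t)>\Delta/2].$$
The polynomial $g$ maps $[0,1]$ into itself and is $\Delta$-Lipschitz there. Its coefficients are at most $4^\Delta$ in magnitude.

Suppose $\lambda$ is at distance at least $\gamma w$ from both endpoints. Then $R(\lambda)\ge\frac12+\frac\gamma4$ if $\lambda$ is inside the interval, and $R(\lambda)\le\frac12-\frac\gamma4$ if it is outside. By Hoeffding's inequality, $g(R(\lambda))$ is within $e^{-\Delta\gamma^2/8}$ of the indicator of the interval. For a suitable $\Delta=O(\gamma^{-2}\log n)$, we get
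$$\|g(R(A))-P\|_F^2\le\delta K/8+\delta/8\le\delta K/4 .\tag{10}$$

**A fast filter.** Apply Lemma 4.1 with $\theta=4\Delta^2|c|/\delta$ to obtain $B$ and $T$. Then
$$|T|\le\frac{|c|}{4\theta}K=\frac{\delta K}{16\Delta^2}.$$
Set $F=g(R(B))$, so that $0\preceq F\preceq I$.

Since $|B-cI|\preceq|B|+|c|I$, the matrix $B-cI$ is $6\theta$-flat. The ratio $\theta/w$ is moderate. So $R(B)$ is fast by Theorem 3.2, and $F$ is fast by Fact 1.7.

The matrix $B-A$ has rank at most $2|T|$. Because $R(\lambda)=w\,\mathrm{Im}\,(\lambda-c-\mathrm iw)^{-1}$, the resolvent identity shows that $R(B)-R(A)$ has rank at most $4|T|$. Its spectral norm is at most $1$. By Fact 1.8,
$$\|F-g(R(A))\|_F\le2\Delta\sqrt{|T|}\le\tfrac12\sqrt{\delta K}.$$
Combining this with (10) proves (b). ∎

## 5 Proofs of the Main Results

*Proof of Theorems 1.3 and 1.4.* We choose $\delta$ at the end.

**The symmetric case.** Apply Theorem 4.2 to $A$. Then apply Theorem 2.1 with $W_j=P_j$ and $G_j=F_j$. Output $Q=V$ and $\Lambda=\sum_jc_jD_j$, and define $E_j=QD_jQ^*-W_j$.

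We have $QD_jQ^*=(UD_jV^*)^*(UD_jV^*)$ and $W_j=W_j^*W_j$. Therefore $\|E_j\|_F\le2\|UD_jV^*-W_j\|_F$.

**The rectangular case.** Apply Theorem 4.2 to the dilation of $A$, and keep only the positive intervals. Let $W_j=\sum u_iv_i^\top$, summed over the singular vector pairs of $A$ whose singular value lies in the $j$-th interval. The upper right block of $P_j$ is $W_j/2$.

Let $G_j$ be twice the upper right block of $F_j$. It is a submatrix of $2F_j-I$, so it is a contraction. It satisfies $\|G_j-W_j\|_F^2\le2\delta K_j$. Apply Theorem 2.1 with $2\delta$ in place of $\delta$. Output $U$, $V$, and $\Sigma=\sum_jc_jD_j$, and define $E_j=UD_jV^*-W_j$.

**The error.** In both cases, the approximation we output equals $\sum_jc_j(W_j+E_j)$. Fix $q\in[1,p]$. Theorem 4.2(c) gives
$$\Big\|A-\sum_jc_jW_j\Big\|_{S_q}\le2\varepsilon\|A\|_{S_q}.$$

Each $E_j$ has rank $O(K_j)$, spectral norm at most $2$, and squared Frobenius norm $O(J^2\delta^{1/5}K_j)$. By Cauchy–Schwarz, $\|E_j\|_*\le CJ\delta^{1/10}K_j$ for an absolute constant $C\geq1$. Hence
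$$\|E_j\|_{S_q}\le2\,(CJ\delta^{1/10}K_j)^{1/q}.$$
By (9), $|c_j|K_j^{1/q}\le8\|A\|_{S_q}$, where a factor of $2$ accounts for the dilation. Therefore
$$\Big\|\sum_jc_jE_j\Big\|_{S_q}\le16J\,(CJ\delta^{1/10})^{1/q}\,\|A\|_{S_q}.$$

Choose $\delta$ so that $CJ\delta^{1/10}=(\varepsilon/16J)^p$. The last bound is then at most $\varepsilon\|A\|_{S_q}$, and the total error is at most $3\varepsilon\|A\|_{S_q}$. Replacing $\varepsilon$ by $\varepsilon/3$ gives the stated accuracy.

The algorithm succeeds with probability at least $0.99$. Since $1/\delta=(\varepsilon^{-1}\log n)^{O(p)}$ and the unitaries are fast, their circuits are constructed in the stated time. ∎

*Proof of Theorem 1.5.* We use [JKMSS24, Algorithm 1, Theorem 2.1 and its proof]. With $O(n\varepsilon^{-2})$ queries and time, it returns a symmetric $\tilde N$ with $O(n\varepsilon^{-2})$ nonzero entries such that $\|\tilde N\|_2\le1$ and $\|N_G-\tilde N\|_F\le\varepsilon\sqrt n/2$.

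Apply Theorem 1.3 to $\tilde N$ with $p=2$ and accuracy $\varepsilon/2$. Since $\|\tilde N\|_F\le\sqrt n$, the total Frobenius error is at most $\varepsilon\sqrt n$. The nuclear norm bound follows from $\|M\|_*\le\sqrt n\,\|M\|_F$. ∎

*Proof of Corollary 1.6.* For (a), apply Theorem 1.5 to both graphs, permute columns so that $\Lambda_G$ and $\Lambda_H$ are sorted, and let $R=Q_GQ_H^*$. Then
$$\|N_G-RN_HR^*\|_*\le2\varepsilon n+\|\Lambda_G-\Lambda_H\|_*\le4\varepsilon n+\sum_i|\lambda_i(N_G)-\lambda_i(N_H)| .$$
The second step uses Mirsky's inequality [Mir60]. The same inequality shows that the last sum is a lower bound on the error of every unitary.

Part (b) is Fact 1.8.

For (c), let $\hat A=U\Sigma V^*$, and let $A_k$ and $\hat A_k$ be the best rank-$k$ approximations of $A$ and $\hat A$. In the Schatten $p$-norm,
$$\|A-\hat A_k\|\le\|A-\hat A\|+\|\hat A-A_k\|\le\|A-A_k\|+2\|A-\hat A\| .\qquad∎$$

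## References

[BGKS22] J. Banks, J. Garza-Vargas, A. Kulkarni, N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.*, 2022.

[Bha97] R. Bhatia. *Matrix Analysis*. Springer, 1997.

[Bha07] R. Bhatia. *Positive Definite Matrices*. Princeton University Press, 2007.

[BJMMR25] R. Bhattacharjee, R. Jayaram, C. Musco, C. Musco, A. Ray. Improved spectral density estimation via explicit and implicit deflation. SODA 2025. arXiv:2410.21690.

[BKM22] V. Braverman, A. Krishnan, C. Musco. Sublinear time spectral density estimation. STOC 2022.

[CKSV18] D. Cohen-Steiner, W. Kong, C. Sohler, G. Valiant. Approximating the spectrum of a graph. KDD 2018.

[CLMMPS15] M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.

[CP15] M. Cohen, R. Peng. $\ell_p$ row sampling by Lewis weights. STOC 2015.

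[CTU21] T. Chen, T. Trogdon, S. Ubaru. Analysis of stochastic Lanczos quadrature for spectrum approximation. ICML 2021.

[DDH07] J. Demmel, I. Dumitriu, O. Holtz. Fast linear algebra is stable. *Numer. Math.*, 2007.

[DS26] M. Dereziński, A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. SODA 2026. arXiv:2507.11724.

[FB19] T. Frerix, J. Bruna. Approximating orthogonal matrices with effective Givens factorization. ICML 2019.

[FMMS16] R. Frostig, C. Musco, C. Musco, A. Sidford. Principal component projection without principal component analysis. ICML 2016.

[GE95] M. Gu, S. Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. *SIAM J. Matrix Anal. Appl.*, 1995.

[Har72] L. A. Harris. Banach algebras with involution and Möbius transformations. *J. Funct. Anal.*, 1972.

[JKMSS24] Y. Jin, I. Karmarkar, C. Musco, A. Sidford, A. V. Singh. Faster spectral density estimation and sparsification in the nuclear norm. COLT 2024. arXiv:2406.07521.

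[KTG14] R. Kondor, N. Teneva, V. Garg. Multiresolution matrix factorization. ICML 2014.

[LGT18] L. Le Magoarou, R. Gribonval, N. Tremblay. Approximate fast graph Fourier transforms via multilayer sparse approximations. *IEEE Trans. Signal Inf. Process. Netw.*, 2018.

[LJS19] S. Li, Y. Jin, D. Shuman. Scalable $M$-channel critically sampled filter banks for graph signals. *IEEE Trans. Signal Process.*, 2019.

[LLY26] R.-H. Li, M. Liao, Y. Yang. Classical and quantum spectral density estimation under local graph access. arXiv:2608.22769.

[Mir60] L. Mirsky. Symmetric gauge functions and unitarily invariant norms. *Quart. J. Math.*, 1960.

[MNSUW18] C. Musco, P. Netrapalli, A. Sidford, S. Ubaru, D. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. ITCS 2018. arXiv:1704.04163.

[PWYY26] P. Peng, Y. Wang, J. Q. Yang, Y. Yang. An exponential lower bound for spectral density estimation on unweighted graphs. arXiv:2606.28188.

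[RD66] B. Russo, H. A. Dye. A note on unitary operators in $C^*$-algebras. *Duke Math. J.*, 1966.

[ST14] D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Anal. Appl.*, 2014.

[Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.

[VXCB16] J. Vogel, J. Xia, S. Cauley, V. Balakrishnan. Superfast divide-and-conquer method and perturbation analysis for structured eigenvalue solutions. *SIAM J. Sci. Comput.*, 2016.
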